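# Electrical Networks with Almost-Linear Reads and Square-Root Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the working memory needed to compute effective resistances, and to solve Laplacian systems with a sparse right-hand side, when the graph is read-only. On sparse graphs, known algorithms either use almost linear memory or read the input polynomially many times over. We show that neither is necessary. For every graph with $m$ edges and polynomially bounded weights, we compute a $(1\pm\epsilon)$ spectral vertex sparsifier for any $\sqrt m$ given vertices with $m^{1+o(1)}/\epsilon^2$ reads and $m^{1/2+o(1)}/\epsilon^2$ words of memory, in polynomial time. At this memory, earlier tradeoffs give $m^{3/2}$ reads on sparse graphs, even for deciding connectivity. The number of reads is optimal up to the factor $m^{o(1)}$ for constant $\epsilon$. We also approximate one effective resistance of a simple unweighted $n$-vertex graph in $\tilde O(n^2/\epsilon^3)$ time and logarithmic space. This improves the $O(mn)$ bound of the random walk and is nearly linear time on dense graphs.

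## 1 Introduction

Let $\mathcal G$ be a connected undirected graph with $n$ vertices, $m$ edges and Laplacian $\mathbf L$. Routing a demand $b\perp\mathbf 1$ electrically costs energy $b^T\mathbf L^\dagger b$. For $b=\mathbf e_s-\mathbf e_t$, this is the effective resistance $R(s,t)$. It can be approximated in nearly linear time (Spielman and Teng, 2004), and also in randomized logarithmic space (Doron et al., 2017). We ask whether an algorithm can economize on input access and on memory at once.

**Definition 1.** An *$\epsilon$-sparsifier* for a vertex set $T_0$ is a weighted graph $\mathcal H$ containing $T_0$ such that $b^T\mathbf L_{\mathcal H}^\dagger b=(1\pm\epsilon)\,b^T\mathbf L^\dagger b$ for every $b\perp\mathbf 1$ supported on $T_0$.

Weights are integers bounded by $m^{O(1)}$. The adjacency arrays are stored consecutively in read-only memory and support two kinds of *reads*:

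- A vertex read returns the degree of a vertex and the position of its array.
- An entry read returns the endpoints and weight of an edge, and the position of its other entry.

For sorted arrays, binary search supplies the other entry. *Memory* counts all writable words, including random bits kept for reuse. Reads and memory correspond to the length and space of a branching program, the standard model for time–space tradeoffs.

**Almost-linear reads.** Broder et al. (1994), Feige (1997) and Kosowski (2013) developed tradeoffs for $s$–$t$ connectivity. With $M$ words, the best bound is Kosowski's $\tilde O(m+n^2/M)$; see Aryanfard et al. (2026) for a recent account. For resistances, combining landmarks with the sampling scheme of Durfee et al. (2019) gives $\tilde O(m^2/M)$ reads when $M\ge\sqrt m$. These bounds leave open whether almost linearly many reads are compatible with memory $m^{1-\Omega(1)}$ on all graphs. We prove that they are.

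**Theorem 2.** *Given $\epsilon\in(0,1)$ and a set $T_0$ of at most $\sqrt m$ vertices, an $\epsilon$-sparsifier for $T_0$ can be computed with high probability using $m^{1+o(1)}/\epsilon^2$ reads, $m^{1/2+o(1)}/\epsilon^2$ words of memory, and polynomial time.*

No expansion or degree assumption is made. The factors $m^{o(1)}$ are $2^{O(\log^{3/4}m\,\log\log m)}$. The almost-linear bound is on reads only: we do not prove that the number of word operations is almost linear.

*Table 1: Reads and memory, for constant $\epsilon$.*

| Method | Reads | Memory | Problem |
|---|---|---|---|
| Sparsification (Kelner and Levin, 2013) | $O(m)$ | $\tilde O(n)$ | resistance |
| Landmarks with Durfee et al. (2019) | $\tilde O(m^2/M)$ | $\tilde O(M)$ | resistance |
| Kosowski (2013) | $\tilde O(m+n^2/M)$ | $\tilde O(M)$ | connectivity |
| This paper | $m^{1+o(1)}$ | $m^{1/2+o(1)}$ | resistance |

**Lower bound.** A standard edge-switching argument shows that the reads cannot be reduced at any density, whatever the memory. Cai et al. (2023) proved such a bound for bounded degrees.

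**Theorem 3.** *For all $n\le m\le n^2$, there are simple unweighted graphs with $O(n)$ vertices and $\Theta(m)$ edges on which approximating $R(s,t)$ within $1\pm1/8$, with probability $2/3$, requires $\Omega(m)$ reads.*

**Logarithmic space.** On dense unweighted graphs, we can bound the running time itself and reduce the memory to a constant number of words.

**Theorem 4.** *In a simple unweighted graph, $R(s,t)$ can be approximated within $1\pm\epsilon$, with probability $0.9$, in $O(n^2\epsilon^{-3}\log^2(n/\epsilon))$ time and $O(\log(n/\epsilon))$ bits of memory.*

*Table 2: Logarithmic space on simple unweighted graphs, for constant $\epsilon$.*

| Method | Time | Problem |
|---|---|---|
| Random walk (Aleliunas et al., 1979; Chandra et al., 1989) | $O(mn)$ | resistance |
| Nonaka et al. (2010); Kosowski (2013) | $\tilde O(n^2)$ | connectivity |
| This paper | $\tilde O(n^2)$ | resistance |

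### 1.1 Technique overview

Add about $\sqrt m$ random terminals to $T_0$. The Schur complement onto the terminals is a sum over random-walk excursions between them. An excursion visits about $\sqrt m$ distinct vertices, so storing the explored region lets us simulate it with about $\sqrt m$ reads. We can therefore afford about $\sqrt m$ excursions.

The difficulty is to sample the important ones. Two expanders may be joined by one long path, while many similar paths lead from each expander back to itself. An excursion through the joining path is rare and indispensable, and locally that path looks like all the others.

We find such excursions from the middle. An auxiliary chain, the *explorer*, proposes long stretches of the true walk and accepts those that visit few distinct vertices. Long paths are cheap for it to cross, so one run crosses many of them. Binary search along a run finds a move across which a harmonic test function changes substantially. Starting from that move, we run the true walk in both directions to obtain an excursion. The explorer is symmetric, which lets us compute an almost unbiased importance weight.

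The main lemma says that almost every excursion across a low-energy test function contains a stretch that the explorer can propose and the search can find. We use this lemma twice: to analyze the explorer by induction on scales, and to analyze the sampler.

### 1.2 Related Work

**Small-space solvers.** Doron et al. (2017) and Murtagh et al. (2017) minimize space without aiming at nearly linear time. Streaming sparsifiers (Kapralov et al., 2014) read the graph once and use $\tilde O(n)$ words.

**Local algorithms.** Andoni et al. (2019), Peng et al. (2021) and Cui et al. (2026) estimate resistances with sublinearly many reads when the spectral gap is large. Theorem 3 rules this out in general.

**Techniques that we use.** Random landmarks are due to Broder et al. (1994), and excursion sampling for Schur complements to Durfee et al. (2019). We use resistance-based sampling (Spielman and Srivastava, 2008) with a decreasing regularizer (Li et al., 2013; Kapralov et al., 2014). Exploiting symmetry to work from both ends is the idea behind bidirectional estimators (Lofgren et al., 2015). Growing a rare path from its middle is familiar from transition path sampling (Bolhuis et al., 2002). Our forward–backward argument is in the spirit of Lyons and Zheng (1988), and our test functions use random-order ball growing as in Mendel and Naor (2007).

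## 2 Preliminaries

**Electrical networks.** We use these standard facts (Lyons and Peres, 2016).

- Resistance is a metric, and $(f(u)-f(v))^2\le R(u,v)\,f^T\mathbf Lf$.
- Foster's theorem states that $\sum_e w_eR(e)=n-1$.
- The Schur complement $\mathbf S$ onto a set $T$ is a Laplacian that preserves the energies of demands on $T$. The value $\phi^T\mathbf S\phi$ is the least energy of an extension of $\phi$, and the harmonic extension attains it.
- Regard the transition probabilities of a symmetric chain on $N$ states as conductances. Starting at $s$, the number of visits to $s$ before hitting $t$ is geometric with mean $R(s,t)$. The expected hitting time is at most $NR(s,t)$.

**Normal form.** If $\epsilon\le m^{-1/4}$, we can store the whole graph, so assume otherwise. Rescaling $\epsilon$, we also assume $\epsilon\le1/10$.

**Lemma 5.** *It suffices to prove Theorem 2 for graphs with $N=2m$ vertices, maximum degree three, and conductances $w_{xy}\in[N^{-c},1/6]$, where $c$ is a constant.*

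Through Section 4 we use this normal form and assume $N$ is large. *The walk* is the symmetric chain $\mathbf P=\mathbf I-\mathbf L$. All resistances are at most $N^{c+1}$. The terminal set $T$ contains $T_0$ and each other vertex independently with probability $N^{-1/2}$. We store $T$ and write $\mathbf S$ for the Schur complement onto it.

**Parameters.** Put
$$\ell=\lceil\log^{1/4}N\rceil,\quad h=\ell^2,\quad K=\lceil N^{(2c+12)/h}\rceil,\quad \Theta=K^h,\quad J=K^\ell,$$
$$B=20h+4,\quad \Gamma=4KB^h,\quad \alpha=1/\Gamma,\quad \eta=\frac{\Gamma^{-2\ell-2}}{JK^3},\quad \Lambda=3+h(\ell+1).$$
Then $N^{2c+12}\le\Theta\le N^{2c+13}$, while $K,J,\Gamma,\Lambda$ and $1/\eta$ are $N^{o(1)}$. Hitting times are at most $N^{c+2}$ in expectation. Hence, from any start, the walk takes more than $\sqrt\Theta$ steps to reach or return to $T$ with probability at most $1/\Theta$.

## 3 Basic representation

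A *trajectory* is a sequence $\gamma=(x_0,\dots,x_p)$ with $p\ge1$ and $x_1,\dots,x_{p-1}\notin T$. Its weight is $P(\gamma)=\prod_i\mathbf P(x_i,x_{i+1})$. It is an *excursion* if $p\ge2$ and $x_0,x_p\in T$. Expanding the inverse in the Schur complement as a geometric series gives the following.

**Fact 6.** *The conductance of $\mathbf S$ between distinct $u,v\in T$ is $w_{uv}+c_{uv}$, where $c_{uv}\le1$ is the total weight of excursions from $u$ to $v$.*

**Definition 7.** A *placement* $(\gamma,o)$ puts a trajectory on the time interval $[o,o+p]\subseteq[0,\Theta]$, where $o$ is an integer, and keeps it constant before and after. Its *mass* is $P(\gamma)/\Theta$.

A *block of level $j$* is an interval $[iK^j,(i+1)K^j]\subseteq[0,\Theta]$. Blocks form a $K$-ary tree of height $h$. A block is *inner* if it lies strictly between $o$ and $o+p$. Its *range* is the number of distinct vertices visited in it. Its *$f$-drop* is the value of $f$ at its left end minus the value at its right end.

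**Definition 8.** For $x\notin T$, let $\operatorname{esc}_f(x,\delta)$ be the probability that the walk from $x$ reaches some $y$ with $|f(y)-f(x)|\ge\delta$ without first returning to $x$ or visiting $T$. We call $f$ *$(\delta,\sigma)$-confining* if $\operatorname{esc}_f(x,\delta)\le1/(K^3\sigma)$ for all $x\notin T$.

The next procedure selects one block of a placement, given an estimate $\hat f$ of $f$.

> **Algorithm 1: Descent$(\hat f,\delta,\sigma)$.** Let $\beta_j=4K\delta B^j$ and start at the root. At a block of level $j$:
> 1. If $j=0$, return the block.
> 2. If some child has $\hat f$-drop at least $\beta_{j-1}$, move to the first such child.
> 3. Otherwise, return the first inner child with $\hat f$-drop at least $4\delta$ and range at most $K^{j-1}/\sigma$. Fail if there is none.

Call a block of level $j$ *tame* if its $f$-drop is at least $3\delta$, and either $j=0$ or the block is inner with range at most $K^j/\sigma$.

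**Lemma 9.** *Let $f$ be $(\delta,\sigma)$-confining. There is a set of exceptional placements, of total mass at most $1/\Theta$, with the following property. On every other placement, Descent returns a tame block whenever $\|\hat f-f\|_\infty\le\delta/10$ and the root has $\hat f$-drop at least $\Gamma\delta$.*

## 4 An Algorithm with Almost-Linear Reads

**The explorer.** Fix a *speed* $\sigma>0$, and let $\sigma_i=\sigma J^{-i}$. At $x\notin T$, the explorer picks one of $\Lambda$ slots uniformly.

- Three slots are reserved for the incident edges. Edge $xy$ is crossed with probability $\min(1,\sigma w_{xy})$.
- There is a slot $(j,i)$ for each $1\le j\le h$ and $0\le i\le\ell$. Let $V=K^j/\sigma_i$. If $V\ge1$, then with probability $1/V$ the explorer simulates the walk for $K^j$ steps or until it hits $T$. It abandons the attempt on visiting more than $V$ distinct non-terminals. Otherwise it moves to the endpoint.

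In all other cases it stays at $x$. The *kind* of a move is "edge" or $(j,i)$. A *run* of the explorer or of the walk continues until it reaches $T$, and is empty if it starts there.

For $y\ne x$, let $A(x,y)/\Lambda$ be the probability of moving from $x$ to $y$. Reversing a stretch of the walk preserves its weight and range, so each kind of move is symmetric between non-terminals. For $u\in T$, set $A(u,x)=A(x,u)$, kind by kind. This makes $A$ a network with no edges inside $T$. Write $\mathcal E_A$ for its energy.

**Lemma 10.** *The $A$-harmonic extension $f$ of any $\phi:T\to[0,1]$ satisfies $\mathcal E_A(f)\le2\Lambda\sigma\,\phi^T\mathbf S\phi$.*

**Lemma 11.** *If $K^3\sigma\le N^{c+2}$ and $\mathcal E_A(f)\le\eta$, then $f$ is $(\alpha,\sigma)$-confining.*

**Test functions.** The *scales* are the $U=O(\log N)$ powers of two in $[N^{-3},N^{c+2}]$.

**Lemma 12.** *Let $\mathbf H$ be a stored Laplacian on $T$ whose resistances lie in $[N^{-2},N^{c+2}]$. For some $\Delta=N^{o(1)}$, we can compute with high probability functions $\phi_a:T\to[0,1]$ and scales $r_a$ such that:*

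1. *$\phi_a^T\mathbf H\phi_a\le16/r_a$;*
2. *each terminal lies in the support of at most $\Delta$ functions;*
3. *each pair $u\ne v$ has an index $a$ with $\{\phi_a(u),\phi_a(v)\}=\{0,1\}$ and $r_a\ge R_{\mathbf H}(u,v)/\Delta$.*

*This takes polynomial time, no reads, and $O(\Delta|T|)$ additional words.*

The *designated index* of a pair is the first index of largest scale whose function takes the values $0$ and $1$ on the pair.

Suppose that $\mathbf S\preceq4\mathbf H$. To scale $r$ we assign speed $\sigma(r)=\eta r/(128\Lambda)$. Let $f_a$ be the harmonic extension of $\phi_a$ for the explorer of speed $\sigma(r_a)$. Lemmas 10–12 give
$$\mathcal E_A(f_a)\le\eta,\qquad f_a\text{ is }(\alpha,\sigma(r_a))\text{-confining}.\tag{1}$$

To estimate $f_a(x)$, average $\phi_a$ over the endpoints of $\lceil200\alpha^{-2}\ln\Theta\rceil$ explorer runs from $x$. Each call to a procedure draws these estimates $\hat f$ afresh, on demand, once per vertex. They are exact on $T$. By Hoeffding's inequality, $\|\hat f-f_a\|_\infty\le\alpha/10$ with probability at least $1-1/\Theta$.

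> **Algorithm 2: Search$(a)$,** on a sequence of explorer moves from $u\in T$ to $v\in T$.
> 1. Fail unless $\phi_a(u)-\phi_a(v)\ge\alpha$.
> 2. Draw $\theta$ uniformly from $\{0,1/\Theta,\dots,1\}$. Fail unless $\phi_a(u)>\theta\ge\phi_a(v)$.
> 3. Starting at $u$, follow the last move out of each vertex. This gives a simple path to $v$.
> 4. Bisect this path to find a move $y\to z$ with $\hat f(y)>\theta\ge\hat f(z)$, and return that move.

The *experiment at $(y,z)$* takes independent explorer runs from $y$ and from $z$. It concatenates the reverse of the first run, a marked move $y\to z$, and the second run. It succeeds if Search$(a)$ returns the marked move. Let $q_a(y,z)$ be its success probability.

**Lemma 13.** *If $f_a(y)-f_a(z)\ge3\alpha$, then $q_a(y,z)\ge\alpha^3/2$.*

**Sampling one edge.** A trial outputs at most one weighted edge. "Stop" means that it outputs nothing.

> **Algorithm 3: Trial.**
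> 1. Choose a scale $r$ and a vertex $x$ uniformly, and let $\sigma=\sigma(r)$. Stop if $x\in T$. Make one explorer step from $x$, and stop unless it reaches a terminal $u$. Reverse that move and append a new explorer run from $x$.
> 2. Choose each index $a$ with $r_a=r$ and $\phi_a(u)>0$ with probability $1/\Delta$. Stop with the remaining probability.
> 3. Run Search$(a)$ to obtain a move $y\to z$. If its kind is "edge" and $\sigma w_{yz}\le1$, set $j=0$. If its kind is $(j,0)$ and $y,z\notin T$, keep that $j$. In every other case, stop.
> 4. Place the move on a uniformly random block $I$ of level $j$. Extend it backward by a run of the walk from $y$, and forward by a run from $z$. Stop if the result does not fit in $[0,\Theta]$. Otherwise it is a placed excursion from some $u'$ to some $v'$.
> 5. Stop unless $u'\ne v'$, the index $a$ is designated for $\{u',v'\}$, $\phi_a(u')=1$, and Descent$(\hat f,\alpha,\sigma)$ returns $I$.
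> 6. Repeat the experiment at $(y,z)$ until it succeeds, at most $G_{\max}=\lceil2\alpha^{-3}\ln\Theta\rceil$ times. Let $G$ be the number of repetitions. Output $\{u',v'\}$ with weight $G\cdot UN\Delta\Lambda/\sigma$.

**Lemma 14.** *The expected weight that a trial puts on $\{u,v\}$ lies in $[c_{uv}-2\Theta^{-1/2},\,c_{uv}]$.*

Each run stores the adjacency arrays of the vertices it visits, including those visited in abandoned attempts. If a run visits more than $k=\lceil40\sqrt N\ln N\rceil$ distinct non-terminals, the whole algorithm *aborts*. Lemmas 13 and 14 refer to the algorithm without this rule.

**Lemma 15.** *With high probability over $T$, the following hold. A trial aborts with probability at most $N^{-10}$, and outputs an edge with probability $O(N^{-1/2})$. It uses $N^{1/2+o(1)}$ words, makes at most $N^{1/2+o(1)}$ reads, and makes $N^{o(1)}$ reads in expectation. Its expected time is polynomial.*

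**The complete algorithm.** Let $\mathbf Z$ be the Laplacian of a unit-weight star on $T$.

> **Algorithm 4.** Set $\mathbf H=\mathbf Z$. For $\lambda=1,\frac12,\frac14,\dots$:
> 1. Compute test functions for $\mathbf H$.
> 2. Let $\hat{\mathbf S}$ consist of the original edges inside $T$, plus the average output of $N^{1+o(1)}/\epsilon^2$ independent trials.
> 3. If $\lambda\le N^{-c-3}$, return $\hat{\mathbf S}$. Otherwise set $\mathbf H=\hat{\mathbf S}+\lambda\mathbf Z$.

Appendix C fixes the number of trials and proves Theorem 2.

## 5 Lower Bound

Take a graph with $2n$ vertices and $m$ edges, and add a hub adjacent to every vertex. Make two copies and join their hubs $s,t$ by an edge. Then $R(s,t)=1$.

Now choose one of the $m$ edges, $xy$, uniformly. Replace it and its copy $x'y'$ by $xx'$ and $yy'$. This changes four array entries and no degree. It also creates the path $s,x,x',t$, so $R(s,t)\le3/4$.

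On the first graph, an algorithm making at most $m/4$ reads inspects one of those four entries with probability at most $1/4$. Its output distributions on the two inputs are therefore within total variation distance $1/4$. An approximation within $1\pm1/8$ distinguishes the inputs, and success probability $2/3$ requires distance at least $1/3$. This proves Theorem 3. ∎

## 6 An Algorithm in Logarithmic Space

Let $\mathcal G$ be simple and unweighted, with degrees $d_u$. For $D\ge1$, consider the following chain. At $u$, it picks a uniform neighbor $v$ and moves there with probability $d_u/(D+d_u+d_v)$. The chain is symmetric, with conductances $1/(D+d_u+d_v)$. Let $R_D$ be its $s$–$t$ resistance, and let $R=R(s,t)$.

This is a variant of the Metropolis walk. The parameter $D$ makes it preserve resistance up to an additive error.

**Lemma 16.** $DR\le R_D\le DR+18n$.

> **Algorithm 5.** For $D=1,2,4,\dots$, let $\hat R_D$ be the average number of visits to $s$ before hitting $t$, over $O(\epsilon^{-2}\log(n/\epsilon))$ simulations from $s$. Once $\hat R_D\ge100n/\epsilon$, return $\hat R_D/D$.

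## 7 Conclusion

For electrical networks, square-root memory is enough to attain the optimal number of reads, up to a subpolynomial factor. On dense simple unweighted graphs, logarithmic space is enough for nearly linear time. Two questions remain open. Can the word operations in Theorem 2 be made almost linear? Can its memory be reduced to $m^{o(1)}$ for a single pair of vertices?

## A Guide to the Appendix

Appendix B analyzes Descent and the explorer. Appendix C analyzes the sampler and proves Theorem 2. Appendix D proves the normal form and Theorem 4.

## B Analysis of Descent and the Explorer

**Proof of Lemma 9.** Let $X_0,\dots,X_\Theta$ be the walk from a uniform start. Its time reversal has the same law. Call a block of length $\tau$ *wild* if it avoids $T$, has range greater than $\tau/\sigma$, and has absolute $f$-drop at least $3\delta$. We first show that wild blocks are scarce.

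Fix $\tau$. For $x\notin T$, let $g(x)$ be the expected number of visits to $x$ at times $0,\dots,\tau$ and before hitting $T$, for the walk started at $x$. Call $x$ *heavy* if $g(x)\le K\sigma$, and *light* otherwise.

*Wild blocks contain heavy vertices.* From any start, let $Y$ count the distinct light vertices visited within $\tau$ steps and before $T$. Each such vertex receives more than $K\sigma$ expected visits by time $2\tau$. Hence $\mathbb EY\le\mu:=3\tau/(K\sigma)$.

If a light vertex exists, then $K\sigma<\tau+1$, so $\mu>1$ and $\lceil2\mu\rceil\le3\mu$. Markov's inequality and the strong Markov property give $\Pr[Y\ge i\lceil2\mu\rceil]\le2^{-i}$. Since $\tau/\sigma=K\mu/3$, a given block is wild and has no heavy vertex with probability at most $2^{-\lfloor K/9\rfloor}\le\Theta^{-5}$.

*Heavy vertices are rarely escaped.* Start at a heavy $x$. The probability of changing $f$ by at least $\delta$ within $\tau$ steps, while avoiding $T$, is at most
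$$g(x)\operatorname{esc}_f(x,\delta)\le K^{-2}.$$
This follows by decomposing at the last visit to $x$ before the change.

A block has a *forward event* if it avoids $T$ and, after its first heavy vertex $z$, it visits a vertex whose value differs from $f(z)$ by at least $\delta$. A *backward event* is the same for the reversed block. Conditioned on the past, a forward event has probability at most $K^{-2}$. So at least $5h$ children of a given block have forward events with probability at most
$$\binom K{5h}K^{-10h}\le\Theta^{-5}.$$
The same bound holds for backward events.

A wild block with a heavy vertex has one of the two events. To see this, let $z$ and $z'$ be its first and last heavy vertices. Without a forward event, $f(z)$ is within less than $\delta$ of both $f(z')$ and the value at the right end. Without a backward event, $f(z')$ is within less than $\delta$ of the value at the left end. The absolute drop would then be less than $3\delta$.

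There are at most $2\Theta$ blocks. Thus, except with probability $6\Theta^{-4}$, no block has more than $10h$ wild children.

*Exceptional placements.* Call a placement exceptional if some block has more than $10h$ wild inner children. For fixed $o$ and $p$,
$$\Pr[(X_o,\dots,X_{o+p})=\gamma]=P(\gamma)/N.$$
There are at most $\Theta^2$ pairs $(o,p)$. The exceptional mass is therefore at most $6N\Theta^{-3}\le1/\Theta$.

*Descent succeeds.* Since $\beta_h=\Gamma\delta$, every level-$j$ block that Descent enters has $\hat f$-drop at least $\beta_j$. Suppose it reaches line 3.

At most two non-inner children have nonzero drop. Together with the wild inner children, they number at most $10h+2=B/2$. They contribute at most $B\beta_{j-1}/2=\beta_j/2$ to the drop. Some other child therefore has $\hat f$-drop at least $\beta_j/(2K)\ge4\delta$. This child is inner and not wild, and its $f$-drop exceeds $3\delta$. Its range is therefore at most $K^{j-1}/\sigma$, so Descent does not fail.

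Every returned block has $\hat f$-drop at least $4\delta$, and hence is tame. ∎

**Proof of Lemma 10.** Let $\psi$ be the $\mathbf L$-harmonic extension of $\phi$, and let $E=\psi^T\mathbf L\psi=\phi^T\mathbf S\phi$. Then
$$\mathcal E_A(f)\le\mathcal E_A(\psi)\le\sum_{x\notin T}\sum_yA(x,y)(\psi(x)-\psi(y))^2.$$
Edge moves contribute at most $2\sigma E$.

Consider a slot $(j,i)$, and put $\tau=K^j$. Ignoring abandonment only increases its contribution. Along the walk stopped at $T$, the process $\psi(X)$ is a martingale. Its one-step variance at $y$ is $\nu(y)=\sum_zw_{yz}(\psi(y)-\psi(z))^2$. Let $\mathbf Q$ be $\mathbf P$ restricted to non-terminals. The contribution is at most
$$\frac{\sigma_i}{\tau}\sum_{p<\tau}\ \sum_{x,y\notin T}\mathbf Q^p(x,y)\,\nu(y)\le2\sigma E,$$
because $\mathbf Q^p$ has column sums at most one. Summing over the slots proves the lemma. ∎

**Proof of Lemma 11.** Let $\delta_i=\Gamma^{-1-i}$. We show that $f$ is $(\delta_i,\sigma_i)$-confining for $i=\ell,\ell-1,\dots,0$. The case $i=0$ is the lemma. The case $i=\ell$ holds because $K^3\sigma_\ell=K^3\sigma/\Theta\le1$.

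Assume the claim for some $i\ge1$, and fix $x\notin T$. Let $e=\operatorname{esc}_f(x,\delta_{i-1})$. This is the total weight of the *escape trajectories*: those that start at $x$, never return to it, and end when $f$ first differs from $f(x)$ by at least $\Gamma\delta_i$.

The placements of escape trajectories of length at most $\sqrt\Theta$ have mass at least $(e-1/\Theta)/2$. Apply Lemma 9 to $f$ and to $-f$, with exact values. Apart from mass $2/\Theta$, each of these placements has a block that is tame for $f$ or $-f$, with parameters $(\delta_i,\sigma_i)$.

Fix a block and a vertex sequence $\omega$ on it. The escape placements carrying $\omega$ there have mass at most $P(\omega)/\Theta$. Indeed, the part before $\omega$, read backward, is stopped at its first visit to $x$. The part after $\omega$ is stopped on escaping. Each family of extensions therefore has total weight at most one. Level $j$ has $\Theta/K^j$ blocks, so
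$$\frac{e-1/\Theta}{2}-\frac2\Theta\le\sum_j\ \sum_{\omega\text{ tame at level }j}\frac{P(\omega)}{K^j}.\tag{2}$$

For $j\ge1$, a tame $\omega$ is an accepted move of kind $(j,i)$. It contributes $\sigma_iP(\omega)/K^j$ to $A$.

For $j=0$, it is an edge $yz$, not inside $T$, with $A(y,z)\le\eta/(9\delta_i^2)<1$. This edge therefore contributes $\sigma w_{yz}\ge\sigma_iP(\omega)$ to $A$.

Every tame sequence changes $f$ by at least $3\delta_i$. Counting both orientations, the right side of (2) is at most $2\eta/(9\delta_i^2\sigma_i)$. Since $\eta\le\delta_i^2/(JK^3)$,
$$e\le\frac5\Theta+\frac4{9K^3\sigma_{i-1}}\le\frac1{K^3\sigma_{i-1}}.\qquad∎$$

## C Analysis of Algorithm 4

**Proof of Lemma 12.** Distances and balls refer to the metric $R_{\mathbf H}$. For each scale $r$, repeat the following construction $\lceil10K^2\ln N\rceil$ times.

Order $T$ randomly. Let $X$ consist of the vertices that precede all other vertices within distance $1.5r$. While $|X|\ge2$, perform the following round.

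For $z\in X$, let $\psi_z(u)$ be the probability that the random walk on $\mathbf H$ from $u$ enters $X$ at $z$. Its energy is the weighted degree of $z$ in the Schur complement onto $X$. The points of $X$ are more than $1.5r$ apart. By Foster's theorem, at least half of the energies are at most $8/(3r)$. Select at least half of the vertices of $X$, each with energy at most $4/r$. For each selected $z$, record
$$\min\{1,\max\{0,\,2\psi_z-\tfrac12\}\}$$
with scale $r$. Then remove the selected vertices from $X$.

Property 1 is immediate. In each round $\sum_z\psi_z=1$, so each terminal enters at most four supports. There are $O(\log N)$ rounds, which gives property 2.

For property 3, take a power of two $r_0$ with $R_{\mathbf H}(u,v)/16\le r_0<R_{\mathbf H}(u,v)/8$. Consider the scales $r=r_0\,256^{-i}$ for $0\le i\le2h$. The ratios
$$|\mathrm{Ball}(u,2r)|\,/\,|\mathrm{Ball}(u,r/128)|$$
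have product at most $N\le K^h$. So at most $h$ of them exceed $K$. The same holds for $v$, and some scale $r$ has both ratios at most $K$.

The two balls of radius $2r$ are disjoint. With probability at least $K^{-2}$, their first vertices $z$ and $z'$ lie within $r/128$ of $u$ and $v$, respectively. With high probability, this occurs in some repetition for every pair. In that repetition, $z,z'\in X$.

By symmetry, suppose $z$ is removed no later than $z'$. In that round, $\psi_z(z)=1$ and $\psi_z(z')=0$. The energy bound gives
$$|\psi_z(u)-1|,\ |\psi_z(v)|\le\sqrt{4/128}<\tfrac14.$$
The recorded function therefore equals $1$ at $u$ and $0$ at $v$. Its scale is at least $R_{\mathbf H}(u,v)/(16\cdot256^{2h})$. Choose $\Delta=N^{o(1)}$ to cover both this loss and the overlap.

All comparisons have constant slack, so inverse-polynomial precision suffices. Gradient descent on the stored matrix supplies it in polynomial time, using $O(|T|)$ extra words. ∎

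**Proof of Lemma 13.** Along an explorer run, $f=f_a$ is a martingale in $[0,1]$. Let $\pi$ be the probability that the run from $y$ stays above $f(y)-\alpha$. Optional stopping gives
$$f(y)\le\pi+(1-\pi)(f(y)-\alpha),$$
so $\pi\ge\alpha$. Likewise, the run from $z$ stays below $f(z)+\alpha$ with probability at least $\alpha$.

Suppose both events occur. Suppose also that $\hat f$ is accurate and that $\theta\in[f(z)+1.1\alpha,\,f(y)-1.1\alpha]$, an interval of length at least $0.8\alpha$. Then both tests in Search pass. Every vertex of the first run has $\hat f>\theta$, and every vertex of the second has $\hat f<\theta$. The marked move is the only move between these two sets, so Search returns it. The total probability is at least $\alpha^3/2$. ∎

**Proof of Lemma 14.** Step 1 chooses a given scale with probability $1/U$. It then produces a given explorer sequence with probability $1/N$ times the product of its transition probabilities.

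Cut this sequence at a move $y\to z$. By symmetry, the reversed prefix has the weight of a run from $y$. The suffix has the weight of a run from $z$. A successful search requires $\phi_a(u)>0$, so step 2 contributes the factor $1/\Delta$. The probability of choosing $a$ and obtaining from Search a move $y\to z$ of kind $\kappa$ is thus
$$\frac{A_\kappa(y,z)\,q_a(y,z)}{UN\Delta\Lambda},\tag{3}$$
where $A_\kappa$ is the contribution of that kind to $A$.

For the analysis, let each move carry its underlying vertex sequence $\omega$. A level-$j$ move accepted in step 3 contributes $\sigma P(\omega)/K^j$ to $A$. This includes $j=0$.

Fix a placed excursion $(\gamma,o)$. Call a block *eligible* if the sequence on it is a move that step 3 accepts. Step 4 chooses a given block with probability $K^j/\Theta$. It produces the rest of $\gamma$ with probability $P(\gamma)/P(\omega)$. By (3), the trial reaches step 5 with index $a$, placement $(\gamma,o)$ and eligible block $I$ with probability
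$$\frac{\sigma\,q_I}{UN\Delta\Lambda}\cdot\frac{P(\gamma)}\Theta,$$
where $q_I$ is $q_a$ evaluated at the ends of $I$.

Step 6 uses fresh randomness, and $q_I\,\mathbb EG=1-(1-q_I)^{G_{\max}}$. Let $a$ be designated for $\{u,v\}$, with $\phi_a(u)=1$. The expected weight on this pair is exactly
$$\sum_{(\gamma,o):\,u\to v}\frac{P(\gamma)}\Theta\sum_{I\text{ eligible}}\Pr[\text{Descent returns }I]\,\bigl(1-(1-q_I)^{G_{\max}}\bigr).\tag{4}$$
The inner sum is at most one, so (4) is at most $c_{uv}$.

For the lower bound, note that the root has drop $1=\Gamma\alpha$. By (1) and Lemma 9, on a non-exceptional placement Descent returns a tame block with probability at least $1-1/\Theta$.

Tame blocks are eligible. For positive levels this is the definition. At level zero, (1) gives $A(y,z)\le\eta/(9\alpha^2)<1$, and hence $\sigma w_{yz}<1$. By Lemma 13, the last factor in (4) is at least $1-1/\Theta$ on tame blocks.

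Keeping only excursions of length at most $\sqrt\Theta$, we find that (4) is at least
$$(1-1/\Theta)^2\Bigl[(1-\Theta^{-1/2})(c_{uv}-1/\Theta)-1/\Theta\Bigr]\ge c_{uv}-2\Theta^{-1/2}.\qquad∎$$

**Proof of Lemma 15.** *Aborts.* A run ends as soon as it visits a terminal, even inside an attempted move. Reveal membership in $T$ only when a vertex is first visited. The run then visits more than $k$ non-terminals with probability at most $(1-N^{-1/2})^k\le N^{-40}$.

Apply Markov's inequality and a union bound over starts and speeds. With high probability over $T$, every type of run exceeds the limit with conditional probability at most $N^{-20}$. Also $|T|=O(\sqrt N)$. A trial uses $N^{o(1)}$ runs, which gives the abort bound and the worst-case bound on reads.

*Expected reads.* An explorer step makes $O(1)$ reads in expectation, because an attempt costing $O(V)$ reads is made with probability $1/V$. In step 1, the expected number of visits to any non-terminal $y$ is $1/N$. This is because the reversed prefixes ending at $y$ are exactly the runs from $y$, whose total weight is one. Step 1 therefore makes $O(1)$ reads in expectation.

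All later reads, and any output, require passing line 1 of Search. Fix $a$, and let $c^A_{uv}$ be the conductances of the Schur complement of the corresponding network $A$. As in Fact 6, given the scale, step 1 has endpoints $(u,v)$ with probability $c^A_{uv}/(N\Lambda)$. By (1),
$$\sum_{\phi_a(u)-\phi_a(v)\ge\alpha}c^A_{uv}\le\frac{\mathcal E_A(f_a)}{\alpha^2}\le1.$$
There are at most $\Delta|T|$ functions, and each is chosen with probability at most $1/\Delta$. So line 1 is passed with probability at most $|T|/N$. The remaining work costs $N^{1/2+o(1)}$ reads, which gives the expected bound.

*Memory.* Search needs only the last move out of each visited vertex. For a run generated in reverse, this is the reversal of the first arrival at that vertex. Both can be recorded online in $O(k)$ words.

To decide whether Descent returns $I$, we need only the children of the ancestors of $I$. During step 4, we record the end vertices of these at most $Kh$ blocks. We also record the ranges of those disjoint in time from the interior of $I$, one block at a time. The block $I$ already satisfies its range condition when $j\ge1$, and has range two when $j=0$. No other range affects whether $I$ is returned.

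*Time.* Edge moves alone give the explorer inverse-polynomial conductances on a connected graph. Its expected hitting time is therefore polynomial, and each step takes polynomial time. ∎

**Proof of Theorem 2.** Put $\mathbf S_\lambda=\mathbf S+\lambda\mathbf Z$. We show that each round starts with
$$\tfrac14\mathbf H\preceq\mathbf S_\lambda\preceq4\mathbf H.\tag{5}$$
Initially this holds because $\mathbf S\preceq\mathbf I$, $\mathbf S\mathbf 1=0$, and the nonzero eigenvalues of $\mathbf Z$ are at least one. Condition (5) implies $\mathbf S\preceq4\mathbf H$ and the resistance bounds required by Lemma 12.

Consider an output edge $\{u,v\}$ with designated index $a$. We have $R_{\mathbf S_\lambda}(u,v)\le4\Delta r_a$. Its weight times this resistance is therefore at most
$$\frac{G_{\max}UN\Delta\Lambda}{\sigma(r_a)}\cdot4\Delta r_a=\frac{512\,G_{\max}UN\Delta^2\Lambda^2}{\eta}=:\Phi=N^{1+o(1)}.$$

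We use the following form of the matrix Bernstein inequality (Tropp, 2012). Take i.i.d. positive semidefinite matrices of dimension at most $N$, with norm at most $\Phi$ and mean at most $\mathbf I$. With high probability, the average of $O(\Phi\epsilon^{-2}\log N)$ of them is within $\epsilon/2$ of the mean in operator norm.

Use this many trials, and normalize their Laplacians by $\mathbf S_\lambda^{\dagger/2}$. By Lemma 14, the bias on a vector $x$ is at most
$$2\Theta^{-1/2}\sum_{\{u,v\}}(x_u-x_v)^2\le2\Theta^{-1/2}N^{c+3}\,x^T\mathbf Sx\le\tfrac\epsilon2\,x^T\mathbf Sx.$$
Consequently,
$$-\epsilon\mathbf S_\lambda\preceq\hat{\mathbf S}-\mathbf S\preceq\epsilon\mathbf S_\lambda.$$
Since $\mathbf S_{\lambda/2}\preceq\mathbf S_\lambda\preceq2\mathbf S_{\lambda/2}$, condition (5) holds in the next round.

In the last round, $\mathbf Z\preceq N^{c+2}\mathbf S$ gives $\mathbf S_\lambda\preceq2\mathbf S$. Thus $\hat{\mathbf S}$ approximates $\mathbf S$ spectrally within $1\pm2\epsilon$. After rescaling $\epsilon$, it is the required sparsifier.

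There are $O(\log N)$ rounds and fewer than $N^2$ trials in total. By Lemma 15 and Chernoff bounds, the following hold with high probability: no trial aborts, the trials make $N^{1+o(1)}/\epsilon^2$ reads, and each round outputs $N^{1/2+o(1)}/\epsilon^2$ edges. The stored sparsifiers, the test functions and one trial therefore fit in the claimed memory. Markov's inequality bounds the total time by a polynomial. ∎

## D Remaining Proofs

**Proof of Lemma 5.** Let $W$ be a polynomial upper bound on the weights. Replace each vertex $v$ by a path on its $d_v$ array entries, with conductances $m^4W$. Each original edge joins its two entries, and the first entry represents $v$. One read of the new graph takes $O(1)$ original reads.

Contracting the paths recovers the original graph, so the energy of a demand cannot decrease. Conversely, a flow $F$ in the original graph extends to the new graph with at most $\sum_{e\ni v}|F_e|$ on each path edge at $v$. The added energy at $v$ is at most
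$$\frac{d_v^2}{m^4W}\sum_{e\ni v}F_e^2\le m^{-2}\sum_{e\ni v}\frac{F_e^2}{w_e}.$$
Energies therefore change by a factor of at most $1+2m^{-2}$. Finally, divide all conductances by $6m^4W$, and undo this scaling in the output. ∎

**Proof of Lemma 16.** Every edge has resistance at least $D$, so $R_D\ge DR$.

Let $\psi$ be the potential of the unit electrical flow from $s$ to $t$ in $\mathcal G$. Using the same flow in the new network gives
$$R_D\le DR+\sum_vd_v\sum_{u\sim v}(\psi(u)-\psi(v))^2.$$

The total current across any level of $\psi$ is at most one. In particular, potentials differ by at most one along each edge. Let $V_j=\{v:j\le\psi(v)<j+1\}$. Every edge touching $V_j$ has both potentials in $[j-1,j+2]$. Integrating the current over these levels shows that such edges have total energy at most three. Hence
$$\sum_{v\in V_j}\sum_{u\sim v}(\psi(u)-\psi(v))^2\le6.$$

The graph is simple, so each $v\in V_j$ has $d_v\le|V_{j-1}|+|V_j|+|V_{j+1}|$. Summing over $j$ gives the additive term $18n$. ∎

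**Proof of Theorem 4.** Let $D^*$ be the first power of two with $R_{D^*}\ge134n/\epsilon$. Since $R\ge1/n$, we have $D^*=O(n^2/\epsilon)$. Also $R_1\le19n$ and $R_{2D}\le2R_D$. Thus $R_D\le268n/\epsilon$ for all $D\le D^*$.

Each visit count is geometric with mean $R_D$. With probability at least $0.99$, all estimates up to $D^*$ are therefore within $1\pm\epsilon/4$. In that case the algorithm stops by $D^*$, at a value of $D$ with $R_D\ge80n/\epsilon$. Lemma 16 gives
$$(1-0.225\epsilon)R_D\le DR\le R_D,$$
so $\hat R_D/D=(1\pm\epsilon)R$.

One simulation takes at most $nR_D=O(n^2/\epsilon)$ expected steps. There are $O(\epsilon^{-2}\log^2(n/\epsilon))$ simulations up to $D^*$. Halting after a sufficiently large multiple of the expected total time adds at most $0.09$ to the failure probability. The algorithm stores only its current vertex and a constant number of polynomially bounded counters. ∎
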